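\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\mM}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\bo}{\mathbf o}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\rs}{\rightsquigarrow}

\title{Long-range oriented percolation\\ without the spread-out condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

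\begin{document}
\maketitle

\begin{abstract}
Let each bond from $(x,n)$ to $(y,n+1)$ be occupied with probability $pD(y-x)$, where $D$ is a symmetric distribution on $\Zd$ with $D(x)\asymp|x|^{-d-\alpha}$ at infinity. Chen and Sakai obtained an infrared bound, mean-field exponents and a limit theorem for $d>2(\alpha\wedge2)$, provided that $D$ is sufficiently spread out. We prove these results for every such $D$ when $d>2\alpha$. For $\alpha\le2$ this is their whole range. For $\alpha<2$ we also determine the two-point function pointwise, up to constants, and show that the pointwise estimate and the limit theorem fail for every $D$ when $d\le2\alpha$.
\end{abstract}

\section{Introduction}
Mean-field behavior of oriented percolation has been established by the lace expansion, which needs a small parameter. For finite-variance models this was done in \cite{NY1,NY2,HS}. For step distributions that decay as $|x|^{-d-\alpha}$, Chen and Sakai \cite{CS1} proved an infrared bound for $d>2(\alpha\wedge2)$, and they identified the limit distribution in \cite{CS2}. Both papers require a spread-out parameter $L$ to be large. Universality predicts that $L$ plays no role. For \emph{unoriented} long-range percolation with $d>3\alpha$, Hutchcroft \cite{H1} recently obtained mean-field behavior with no small parameter, by following the model as a cutoff on bond lengths is removed.

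In this paper we dispense with large $L$ for oriented percolation whenever $d>2\alpha$. This settles the range of \cite{CS1} for all infinite-variance models, and it covers some finite-variance models in every dimension $d\ge5$. We also show that $2\alpha$ is the exact threshold when $\alpha<2$.

The proof has two stages. The first uses the cutoff flow and the bootstrap over scales of \cite{H1}. At cutoff $r$ the susceptibility $\chi$ is of order $r^\alpha$, and the tree-graph inequality \cite{AN} bounds the relative error in the flow by $r^{-d}\chi^3$. This is small only for $d>3\alpha$. By conditioning on the first occupied path we improve the error to $r^{-d}\chi^2$, in a pointwise form that also controls the dependence on time and space. The second stage is a lace expansion along the first occupied path, in which the path is cut only at bonds longer than $r$. Its small parameter is $r^{2\alpha-d}$, which we are free to choose.

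\subsection{Model}
Fix $d\ge1$ and $\alpha>0$. Let $D$ be a probability distribution on $\Zd$ that is invariant under permutations and sign changes of the coordinates, and assume that, for some $\ell<\infty$,
\begin{align}\label{D}
D(x)\asymp|x|^{-d-\alpha}\qquad(|x|\ge\ell).
\end{align}
The distributions of \cite{CS1} satisfy this for every $L$. Constants $c,C\in(0,\infty)$, including those implicit in $\asymp$ and $O(\cdot)$, may depend on $D$, but not on $p$ or on the space, time and Fourier variables. Put $\psi(k)=1-\hat D(k)=\sum_x(1-\cos k\cdot x)D(x)$. By \eqref{D} and symmetry, $\psi(k)\ge c|k|^2$ on $[-\pi,\pi]^d$, and $|k|^2/\psi(k)$ has a limit as $k\to0$, which is zero exactly when $\alpha\le2$. If $\alpha<2$, then $\psi(k)\asymp|k|^\alpha$.

The bonds $((x,n),(y,n+1))$ of $\Zd\times\mathbb Z_+$ are occupied independently with probabilities $pD(y-x)$. We use bold letters for space-time vertices, with $\bo=(o,0)$, and write $\bx\to\by$ if an occupied oriented path, possibly of length zero, leads from $\bx$ to $\by$. Let $\cC$ be the set of vertices reached from $\bo$, and $\cC_n$ its part at time $n$. Define
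\begin{gather*}
\varphi_p(x,n)=\mP_p(\bo\to(x,n)),\qquad Z_p(k;n)=\sum_x\varphi_p(x,n)e^{ik\cdot x},\qquad Z_p(n)=Z_p(0;n),\\
\chi_p=\mE_p|\cC|,\qquad \Theta_p=\mP_p(|\cC|=\infty),\qquad\pc=\sup\{p:\chi_p<\infty\}.
\end{gather*}
For a space-time function $f$ we write $\hat f(k,z)=\sum_{x,n}f(x,n)e^{ik\cdot x}z^n$. The symbol $*$ is space-time convolution, in which a step distribution such as $D$ is placed at time $1$. The Markov property gives
\begin{align}\label{n+1}
(n+1)\varphi_p(x,n)\le(\varphi_p*\varphi_p)(x,n),
\end{align}
and shows that $Z_p(n)$ is submultiplicative. With $m_p^{-1}=\inf_{n\ge1}Z_p(n)^{1/n}$ we have
\begin{align}\label{basic}
Z_p(n)m_p^n\ge1,\qquad1\le pm_p\le\|D\|_\infty^{-1},\qquad m_p>1\ \ (p<\pc),\qquad m_{\pc}=1.
\end{align}
The second relation holds because $(p\|D\|_\infty)^n\le Z_p(n)\le p^n$. The last follows from the thinning bound $(p/p')^nZ_{p'}(n)\le Z_p(n)\le Z_{p'}(n)$ for $p<p'$. We also use the standard fact that $\pc\|D\|_\infty<1$. (Keep a most likely step and one other step. The resulting planar model percolates when the first step has probability near $1$.)

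\subsection{Main results}
None of the following statements assumes anything about $D$ beyond symmetry and \eqref{D}.

\begin{theorem}\label{thm:IR}
Let $d>2\alpha$. There is a $C<\infty$ such that, for $p\in(0,\pc]$, $k\in[-\pi,\pi]^d$ and $|z|<m_p$,
\begin{align}\label{IR}
|\hat\varphi_p(k,z)|\le\frac C{p(m_p-|z|)+|\arg z|+1-\hat D(k)}.
\end{align}
\end{theorem}

For $L\gg1$ this is \cite[Theorem~1.2]{CS1}. The critical exponents also take their mean-field values.

\begin{corollary}\label{cor}
Let $d>2\alpha$. Then $\chi_p^{-1}\asymp m_p-1\asymp\pc-p$ as $p\uparrow\pc$, and $\Theta_p\asymp p-\pc$ as $p\downarrow\pc$. Moreover, $\mP_{\pc}(|\cC|\ge n)\asymp n^{-1/2}$ and $\mP_{\pc}(\cC_n\ne\varnothing)\asymp n^{-1}$.
\end{corollary}

The next theorem removes the large-$L$ condition from \cite[Theorem~1.5]{CS1} and from the limit theorem of \cite{CS2}.

\begin{theorem}\label{thm:limit}
Let $d>2\alpha$ and $0<\epsilon<1\wedge\frac{d-2\alpha}\alpha$. For $p\in(0,\pc]$ there are $C_1(p),C_2(p)\asymp1$ with the following properties.
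\begin{enumerate}[(i)]
\item $Z_p(n)=C_1m_p^{-n}(1+O(n^{-\epsilon}))$.
\item If $k_n\to0$ and $n(1-\hat D(k_n))\to u<\infty$, then $Z_p(k_n;n)/Z_p(n)\to e^{-C_2u}$.
\end{enumerate}
If $\alpha\le2$, then $C_2=pm_pC_1$.
\end{theorem}

With the spatial scaling used in \cite{CS1,CS2}, one has $u=|k|^{\alpha\wedge2}$. If $d\ge5$ and $2<\alpha<d/2$, the limit is Gaussian. This applies, for instance, to the nearest-neighbor distribution with an arbitrarily small power-law tail added.

Pointwise estimates are known for unoriented long-range models \cite{CS3,H3}. To our knowledge the following oriented version is new even for $L\gg1$.

\begin{theorem}\label{thm:point}
Let $\alpha<2$ and $d>2\alpha$. Uniformly in $p\in(0,\pc]$, $x\in\Zd$ and $n\ge2$,
\begin{align}\label{point}
\varphi_p(x,n)\,m_p^n\asymp\frac n{(n^{1/\alpha}+|x|)^{d+\alpha}}.
\end{align}
\end{theorem}

Our last result is a converse.

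\begin{theorem}\label{thm:conv}
Let $\alpha<2$ and $d\le2\alpha$. At $p=\pc$, statements (i) and (ii) of Theorem~\ref{thm:limit} cannot both hold, and the upper bound in \eqref{point} is false. If $d=1$, then \eqref{IR} is false as well.
\end{theorem}

Thus, for $\alpha<2$, the conclusions of Theorems~\ref{thm:limit} and~\ref{thm:point} each hold if and only if $d>2\alpha$. Hyperscaling inequalities such as those of Sakai \cite{S2} exclude mean-field exponents strictly below the critical dimension. Theorem~\ref{thm:conv} includes $d=2\alpha$, where only logarithmic corrections are expected.

One part of the range of \cite{CS1} is not reached here. For $\alpha>2$ and $4<d\le2\alpha$, the tail is too light for our argument, and \eqref{IR} remains open for small $L$. We also do not treat $(d,\alpha)=(4,2)$, or disprove \eqref{IR} itself when $2\le d\le2\alpha<4$.

\subsection{Organization}
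Section~\ref{s:main} derives Theorem~\ref{thm:IR}, Theorem~\ref{thm:limit} and Corollary~\ref{cor} from three propositions. Section~\ref{s:first} introduces the first occupied path, and Sections~\ref{s:flow}--\ref{s:exp} prove the propositions. Sections~\ref{s:point} and~\ref{s:conv} prove Theorems~\ref{thm:point} and~\ref{thm:conv}. We use the Harris and BK inequalities and Russo's formula as in \cite[Chapter~2]{G}.

\section{Proof of the main results}\label{s:main}
\subsection{Truncation and the key propositions}
Let $p\in(0,\pc]$, $\mu=pm_p$ and $\kappa=d-2\alpha$. For an integer $j\ge0$ and $s\in[j,j+1]$, set
\[
D_s(x)=D(x)\big(\ind{|x|\le2^j}+(s-j)\ind{2^j<|x|\le2^{j+1}}\big),\qquad D_\infty=D.
\]
Let $\varphi_s$ be the two-point function for the bond probabilities $pD_s$, and put
\[
f_s(x,n)=\varphi_s(x,n)\,m_p^n,\qquad F_s(n)=\sum_xf_s(x,n),\qquad X_s(\rho)=\hat f_s(0,\rho).
\]
Here $m_p\ge1$ always refers to the untruncated model. We omit the index $s$ when $s=\infty$. Note that $F(n)\ge1$ and $\mu\asymp1$.

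\begin{proposition}\label{p:flow}
Let $d>2\alpha$. There are an integer $s_0$ and a $t_0>0$ such that the following hold.
\begin{enumerate}[(i)]
\item $F_s(n)\le C\exp(-cn2^{-\alpha s})$ for $s\in[s_0,\infty]$, and $f(x,n)\le Cn^{-d/\alpha}$ for $n\ge1$.
\item For $\rho\in[\frac12,1)$ and $k\in[-\pi,\pi]^d\setminus\{0\}$, let
\[
Y=\frac{X(\rho)-\hat f(k,\rho)}{X(\rho)^2},\qquad t=\frac{\psi(k)}{1-\rho}.
\]
If $t\le t_0$, then $Y\asymp\psi(k)$. For fixed $p$, the ratio $Y/\psi(k)$ has a limit $b_p$ as $k\to0$, $\rho\to1$ and $t\to0$. If $\alpha\le2$, then $b_p=\mu$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:lace}
Let $d$ and $\epsilon$ be as in Theorem~\ref{thm:limit}. Let $s\ge s_0$ be an integer, $R=2^{\alpha s}$ and $D^>=D-D_s$. Every enumeration of $\Zd$ gives functions $\pi^{(N)}\ge0$ such that $\pi=\sum_{N\ge0}(-1)^N\pi^{(N)}$ satisfies
\begin{align}\label{lace}
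f=\pi+\mu\,\pi*D^>*f.
\end{align}
With $C$ independent of $s$ and of the enumeration, they have the following properties.
\begin{enumerate}[(a)]
\item $\sum_N\pi^{(N)}(x,n)\le\mu^nD^{\star n}(x)$, where $D^{\star n}$ is the $n$-step distribution.
\item $\sum_{x,n}(1+n/R)^{1+\epsilon}\pi^{(N)}(x,n)\le C(N+1)^2R\,(C2^{-\kappa s})^N$.
\item If the enumeration starts with $y$ and $|y|\le2^s$, then $\pi^{(0)}(x+y,n+1)\ge\mu D(y)\pi^{(0)}(x,n)$.
\end{enumerate}
\end{proposition}

Equation \eqref{lace} determines $\pi$ by induction on $n$. Hence $\pi$ is symmetric in $x$, although the individual terms need not be.

\begin{proposition}\label{p:exp}
For any $d$ and $\alpha$, suppose that $A=\sup_nZ_{\pc}(n)<\infty$. Then $\chi_p\asymp(\pc-p)^{-1}$ as $p\uparrow\pc$, and $\Theta_p\le C(p-\pc)$ as $p\downarrow\pc$. Moreover, $\mP_{\pc}(|\cC|\ge n)\asymp n^{-1/2}$ and $\theta(n):=\mP_{\pc}(\cC_n\ne\varnothing)\asymp n^{-1}$.
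\end{proposition}

\subsection{Infrared bound}
\begin{proof}[Proof of Theorem~\ref{thm:IR}]
With $\zeta=z/m_p$, the claim is equivalent to
\begin{align}\label{IR2}
|\hat f(k,\zeta)|\le\frac C{|1-\zeta|+\psi(k)}\qquad(|\zeta|<1).
\end{align}
Let $s$ be large enough that the bounds in Proposition~\ref{p:lace}(b) are summable in $N$. Put $Q(k,\zeta)=1-\mu\zeta\hat D^>(k)\hat\pi(k,\zeta)$ for $|\zeta|\le1$. Then $Q\hat f=\hat\pi$ for $|\zeta|<1$. Since $X(\rho)\ge(1-\rho)^{-1}$ and $\hat\pi$ is bounded,
\begin{align}\label{Q0}
Q(0,1)=0.
\end{align}
We use one value of $s$ near $(k,\zeta)=(0,1)$ and a larger value elsewhere.

\emph{Near $(0,1)$.} Fix $s$. By (b), $\hat\pi$ and $\partial_\zeta\hat\pi$ are bounded and $\epsilon$-H\"older in $\zeta$. By (a) and (b), they are continuous in $k$. Both statements are uniform in $p$ and in the other variable. By \eqref{Q0}, $\hat\pi(0,1)\ge1/\mu$. So there is an $\eta>0$ such that $|\hat\pi|\ge c$ on
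\[
U=\{(k,\zeta):|k|\le\eta,\ |1-\zeta|\le\eta,\ |\zeta|\le1\}.
\]
On $U$ put $G=Q/\hat\pi$, which equals $1/\hat f$ when $|\zeta|<1$. The numbers $b(k)=G(k,1)$ and $a(k)=-\partial_\zeta G(k,1)$ are real, and
\begin{gather}
G=b(k)+a(k)(1-\zeta)+O(|1-\zeta|^{1+\epsilon}),\qquad\partial_\zeta G=-a(k)+O(|1-\zeta|^\epsilon),\label{taylor}\\
|\partial_\zeta G(k,\zeta)-\partial_\zeta G(0,\zeta)|\le\varpi(k),\label{mod}
\end{gather}
where $\varpi$ does not depend on $p$ and $\varpi(k)\to0$ as $k\to0$. Proposition~\ref{p:flow}(i) gives $F(n)\asymp1$, so $G(0,\rho)\asymp1-\rho$. Hence $b(0)=0$ and $a(0)\asymp1$.

For small $k\ne0$, choose $t=\sqrt{\varpi(k)+\psi(k)}$ and $1-\rho=\psi(k)/t$. Both tend to $0$ with $k$. By Proposition~\ref{p:flow}, $X(\rho)Y=O(t)$, so
\[
G(k,\rho)-G(0,\rho)=\frac Y{1-X(\rho)Y}=Y+O(t\psi(k)).
\]
By \eqref{mod}, the left side differs from $b(k)$ by at most $(1-\rho)\varpi(k)\le t\psi(k)$. After decreasing $\eta$, we therefore have
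\begin{align}\label{ab}
a(k)\asymp1,\qquad b(k)\asymp\psi(k)\qquad(|k|\le\eta),\qquad\qquad\lim_{k\to0}\frac{b(k)}{\psi(k)}=b_p.
\end{align}
Since $\Re(1-\zeta)\ge0$, we have $|b+a(1-\zeta)|^2\ge b^2+a^2|1-\zeta|^2$. Decreasing $\eta$ once more, \eqref{taylor} gives \eqref{IR2} on $U$.

\emph{Outside $U$.} It suffices to show that $\hat f$ is bounded there. Fix $y_0$ with $|y_0|\ge\ell+1$, and let $\mathcal Y=\{y_0,y_0+e_1,\dots,y_0+e_d\}$. The function $\max_{y\in\mathcal Y}|1-\zeta e^{ik\cdot y}|$ vanishes only at $(0,1)$, so it is bounded below outside $U$. Given $(k,\zeta)\notin U$, take a maximizing $y$ and an enumeration that starts with $y$. Put $\vartheta=\mu D(y)\in[c,1]$. For large $s$, (c) gives
\[
\pi^{(0)}(x,n)\ge\tfrac\vartheta2\big(\pi^{(0)}(x,n)+\pi^{(0)}(x-y,n-1)\big).
\]
We bound the transform of the difference of the two sides by its total mass. Since $|1+w|\le2-\frac14|1-w|^2$ for $|w|\le1$, this yields
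\[
|\hat\pi^{(0)}(k,\zeta)|\le\big(1-\vartheta+\tfrac\vartheta2|1+\zeta e^{ik\cdot y}|\big)\hat\pi^{(0)}(0,1)\le(1-c_1)\hat\pi^{(0)}(0,1),
\]
where $c_1>0$ depends on $\eta$ but not on $s$. As $\hat D^>(0)\le C/R$, (b) shows that the terms with $N\ge1$ contribute $O(2^{-\kappa s})$ to $Q$. By \eqref{Q0}, $\mu\hat D^>(0)\hat\pi^{(0)}(0,1)=1+O(2^{-\kappa s})$. Consequently $|1-Q(k,\zeta)|\le1-c_1+O(2^{-\kappa s})$. Fixing $s$ large gives $|Q|\ge c_1/2$, and so $|\hat f|\le CR/c_1$.
\end{proof}

\subsection{Limit distribution}
\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We extract coefficients by the Tauberian method of \cite{NY2,CS1}. Return to the first value of $s$ above. For $|k|\le\eta$, put $H(\zeta)=\hat f(k,\zeta)-(b(k)+a(k)(1-\zeta))^{-1}$. Then
\[
|H'(\zeta)|\le C|1-\zeta|^{\epsilon-2}\qquad(|\zeta|<1).
\]
For $|1-\zeta|\le\eta$, this follows from \eqref{taylor}, because $|G|$ and $|b+a(1-\zeta)|$ are both at least $c|1-\zeta|$. Elsewhere, $\partial_\zeta\hat f=(\partial_\zeta\hat\pi+\mu\hat D^>\hat\pi^2)/Q^2$, and $1/Q=1+\mu\zeta\hat D^>\hat f$ is bounded by \eqref{IR2}.

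Cauchy's formula for $H'$ on the circle $|\zeta|=n/(n+1)$ shows that the $n$th coefficient of $H$ is $O(n^{-\epsilon})$. Thus, uniformly in $|k|\le\eta$,
\[
Z_p(k;n)\,m_p^n=\frac1{a(k)+b(k)}\Big(1+\frac{b(k)}{a(k)}\Big)^{-n}+O(n^{-\epsilon}).
\]
By \eqref{mod} and \eqref{ab}, the theorem holds with $C_1=1/a(0)$ and $C_2=b_p/a(0)$.
\end{proof}

\subsection{Critical exponents}
\begin{proof}[Proof of Corollary~\ref{cor}]
Since $F(n)\asymp1$, Proposition~\ref{p:exp} applies, and $\chi_p=\sum_nF(n)m_p^{-n}\asymp m_p/(m_p-1)$. The only remaining bound is $\Theta_p\ge c(p-\pc)$ as $p\downarrow\pc$. This is the mean-field lower bound of Aizenman and Barsky \cite{AB}, which holds for translation-invariant oriented models with summable bond probabilities.
\end{proof}

\section{The first occupied path}\label{s:first}
In this section, a bond with displacement $y$ is occupied with probability $q(y)$, for any summable $q$. We write $\varphi$ and $Z$ for the corresponding quantities, and put $S(t)=\sum_{i=0}^tZ(i)$. Let $\cB_t^{\bw}$ be the set of vertices at time $t$ that are connected to $\bw$.

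Fix an enumeration of $\Zd$, with associated order $\prec$. A path $\gamma=(\gamma_0,\dots,\gamma_n)$ from $\gamma_0=o$ has steps $y_i=\gamma_{i+1}-\gamma_i$ and weight $q(\gamma)=\prod_iq(y_i)$. Paths of length $n$ are well-ordered lexicographically by their steps. For a path $\gamma$ and a bond configuration, write $i\rs t$ if there is an occupied path from $(\gamma_i,i)$ to $(\gamma_t,t)$ whose first step is $\prec y_i$. Let
\[
K[a,b]=\ind{\text{there is no }i\rs t\text{ with }a\le i<t\le b},\qquad W(\gamma)=\mE K[0,n].
\]
The variable $K[a,b]$ is decreasing, and it depends only on the bonds between times $a$ and $b$.

\begin{lemma}\label{l:first}
Let $\bw=(x,n)$. Then
\begin{align}\label{rep}
\varphi(\bw)=\sum_{\gamma:\gamma_n=x}q(\gamma)W(\gamma).
\end{align}
Moreover,
\begin{align}
\mE\big[|\cC_t|;\bo\to\bw\big]&\le S(t)\varphi(\bw)&&(t\ge0),\label{sp1}\\
\mE\big[|\cB_t^{\bw}|;\bo\to\bw\big]&\le S(n-t)\varphi(\bw)&&(0\le t\le n),\label{sp2}\\
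\mE\big[|\cC_t||\cB_{t+1}^{\bw}|;\bo\to\bw\big]&\le S(t)S(n-t-1)\varphi(\bw)&&(0\le t<n).\label{sp3}
\end{align}
\end{lemma}

\begin{proof}
The path $\gamma$ is the first occupied path to $\bw$ if and only if it is occupied and $K[0,n]=1$. A path that realizes $i\rs t$, stopped at its first return to $\gamma$, uses no bond of $\gamma$. So $K[0,n]$ does not depend on the bonds of $\gamma$, which proves \eqref{rep}.

For increasing $g\ge0$, the Harris inequality on the remaining bonds gives
\[
\mE[g;\gamma\text{ is first}]\le q(\gamma)W(\gamma)\,\mE[g\mid\gamma\text{ is occupied}].
\]
Given that $\gamma$ is occupied, every vertex of $\cC_t$ is reached from some $(\gamma_i,i)$, $i\le t$, without using a bond of $\gamma$. The conditional mean of $|\cC_t|$ is therefore at most $S(t)$. In the same way, that of $|\cB_t^{\bw}|$ is at most $S(n-t)$. Finally, $\cC_t$ and $\cB_{t+1}^{\bw}$ are conditionally independent, since they depend on disjoint time intervals. Summing over $\gamma$ completes the proof.
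\end{proof}

\begin{lemma}\label{l:russo}
Let $q$ be finitely supported, and let $\dot\varphi$ be the derivative of $\varphi$ in a finitely supported direction $\dot q\ge0$. Then, for $n\ge1$,
\[
0\le(\varphi*\dot q*\varphi)(x,n)-\dot\varphi(x,n)\le\|\dot q\|_\infty\,n\,S(n-1)^2\,\varphi(x,n).
\]
\end{lemma}

\begin{proof}
Let $\bw=(x,n)$. By Russo's formula, $\dot\varphi(\bw)=\sum_b\dot q(b)\,\mP(b\text{ is pivotal for }\bo\to\bw)$. A bond $b=(\bu,\bv)$ is pivotal exactly when $\bo\to\bu$ and $\bv\to\bw$, but $\bo$ is not connected to $\bw$ without $b$. The first two events are independent. So the difference in the statement is nonnegative and at most
\[
\|\dot q\|_\infty\sum_{t=0}^{n-1}\mE\big[|\cC_t||\cB^{\bw}_{t+1}|;\bo\to\bw\big].
\]
Now apply \eqref{sp3}.
\end{proof}

\section{Proof of Proposition~\ref{p:flow}}\label{s:flow}
A dot denotes $d/ds$ at non-integer $s$. For large $s$, \eqref{D} gives
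\[
V_s:=\sum_x\dot D_s(x)\asymp2^{-\alpha s},\qquad\|\dot D_s\|_\infty\le C2^{-(d+\alpha)s}.
\]
Let $\chi_s=\sum_{x,n}\varphi_s(x,n)$ and $e_s=p\|\dot D_s\|_\infty\chi_s^2$. Lemma~\ref{l:russo} and \eqref{n+1} yield the flow equation
\begin{align}\label{flow}
\dot f_s=\mu f_s*\dot D_s*f_s-E_s\ge0,\qquad0\le E_s\le e_s\,f_s*f_s.
\end{align}
By dominated convergence, it may be summed against $e^{ik\cdot x}\rho^n$ on any interval of $s$ on which $X_s(\rho)$ is finite. We also need an elementary fact.

\begin{lemma}\label{l:sub}
If $g\ge0$ is submultiplicative and $\sum_ng(n)\rho^n\le M/(1-\rho)$ for all $\rho\in(0,1)$, then $g(n)\le(eM)^2$ for all $n\ge1$.
\end{lemma}

\begin{proof}
We have $\sqrt{g(n)}\le\frac1{n+1}\sum_{t=0}^n\sqrt{g(t)g(n-t)}\le\frac1{n+1}\sum_{t=0}^ng(t)$. The last expression is at most $eM$, by the hypothesis with $\rho=n/(n+1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:flow}(i)}
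We first show that, for suitable $M$ and $s_0$,
\begin{align}\label{X}
X_s(1)\le M2^{\alpha s}\qquad(s_0\le s<\infty).
\end{align}
The bootstrap is modeled on \cite{H1}. Let $p<\pc$ and $\frac12\vee m_p^{-1}\le\rho<1$. Then $\chi_s\le X_s(\rho)\le X(\rho)<\infty$, and \eqref{flow} gives, for large $s$,
\[
-\frac d{ds}\frac1{X_s(\rho)}\ge\mu\rho V_s-e_s\ge2^{-\alpha s}\big(c_1-c_22^{-ds}X_s(\rho)^2\big).
\]
Put $M=4\alpha\log2/c_1$. Choose an integer $s_0$ so large that this inequality holds for $s\ge s_0$, that $2^{s_0}\ge\ell$ and $\sum_xD_{s_0}(x)\ge\frac12$, and that $c_2M^22^{-\kappa s_0}\le c_1/2$.

Let $s_*\ge s_0$ be minimal such that $X_s(\rho)\le M2^{\alpha s}$ for all $s\ge s_*$. It is finite because $X(\rho)<\infty$. Integration over $[s_*,\infty)$ gives
\[
\frac1{X_{s_*}(\rho)}\ge\frac{c_1}2\int_{s_*}^\infty2^{-\alpha s}ds=\frac2M2^{-\alpha s_*}.
\]
By continuity, $s_*=s_0$. Letting $\rho\uparrow1$ proves \eqref{X} for $p<\pc$. For $p=\pc$ we have $X_s(1)=\chi_s$, and we let $p\uparrow\pc$. In particular,
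\begin{align}\label{g}
g_s:=e_sX_s(1)\le C2^{-\kappa s}\qquad(s\ge s_0),
\end{align}
which is integrable.

Next fix $\rho\in(0,1)$, and let $B_s=X_s(\rho)^{-1}-X_s(1)^{-1}$. By \eqref{flow},
\[
\dot B_s=\mu(1-\rho)V_s+\frac{\hat E_s(0,\rho)}{X_s(\rho)^2}-\frac{\hat E_s(0,1)}{X_s(1)^2}\ge-\frac{\hat E_s(0,1)-\hat E_s(0,\rho)}{X_s(1)^2}.
\]
The bound on $E_s$ is pointwise, so it can be summed against $1-\rho^n\ge0$. This gives
\[
\dot B_s\ge-e_s\Big(1-\frac{X_s(\rho)^2}{X_s(1)^2}\Big)\ge-2g_sB_s.
\]
The term $n=1$ of $X_{s_0}(1)-X_{s_0}(\rho)$, together with \eqref{X}, shows that $B_{s_0}\ge c(1-\rho)$. By \eqref{g}, $B_s\ge c(1-\rho)$ for all $s\ge s_0$. Hence
\begin{align}\label{Xrho}
X_s(\rho)\le X(\rho)\le\frac C{1-\rho},
\end{align}
and Lemma~\ref{l:sub} gives $F_s(n)\le F(n)\le C$. By \eqref{X}, there is an $n_0$ with $1\le n_0\le\lceil2M2^{\alpha s}\rceil$ and $F_s(n_0)\le\frac12$. Submultiplicativity then gives $F_s(n)\le C2^{-\lfloor n/n_0\rfloor}$, which is the first claim.

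For the second claim, \eqref{flow} gives $\dot f_s(x,n)\le\mu\|\dot D_s\|_\infty\sum_{t<n}F_s(t)F_s(n-1-t)$. Therefore
\[
f(x,n)\le F_{s_0}(n)+Cn\int_{s_0}^\infty2^{-(d+\alpha)s}\exp(-cn2^{-\alpha s})\,ds\le Cn^{-d/\alpha}.
\]
This proves (i).\qed

\subsection{Proof of Proposition~\ref{p:flow}(ii)}
Fix $k$ and $\rho$, and write $X_s=X_s(\rho)$ and $\psi=\psi(k)$. Set
\[
Y_s=\frac{X_s-\hat f_s(k,\rho)}{X_s^2},\qquad v_s=\frac{\hat f_s(k,\rho)}{X_s}=1-X_sY_s,\qquad\psi_s=\sum_x(1-\cos k\cdot x)D_s(x).
\]
Differentiating with \eqref{flow}, we find
\[
\dot Y_s=\mu\rho\big(\dot\psi_sv_s^2-V_s(1-v_s)^2\big)+\frac{2Y_s\hat E_s(0,\rho)}{X_s}-\frac{\hat E_s(0,\rho)-\hat E_s(k,\rho)}{X_s^2}.
\]
Both fractions lie in $[0,2g_sY_s]$. For the second, sum the bound on $E_s$ against $(1-\cos k\cdot x)\rho^n$ to get the upper bound $e_s(1-v_s^2)\le2e_sX_sY_s$. Thus
\begin{align}\label{Y}
\dot Y_s=\mu\rho\dot\psi_s+\beta_sY_s-h_s,\qquad|\beta_s|\le2g_s,
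\end{align}
where $h_s=\mu\rho(\dot\psi_s(1-v_s^2)+V_sX_s^2Y_s^2)\ge0$.

The function $f_{s_0}$ has finite-range steps and decays exponentially in time, so $Y_{s_0}\le C|k|^2\le C\psi$. Its term $n=1$ gives $Y_{s_0}\ge c\psi_{s_0}$. By \eqref{Y} and \eqref{g}, $Y_s\le C\psi$ for all $s\ge s_0$, and then $1-v_s\le Ct$ by \eqref{Xrho}. Also, \eqref{X} and \eqref{Xrho} give $\int_{s_0}^\infty V_sX_s^2\,ds\le C/(1-\rho)$. It follows that $\int_{s_0}^\infty h_s\,ds\le Ct\psi$. Solving the linear equation \eqref{Y}, we obtain
\[
Y\ge c\psi_{s_0}+c(\psi-\psi_{s_0})-Ct\psi.
\]
So $Y\asymp\psi$ when $t$ is small.

Integrating \eqref{Y} from $s$ to $\infty$ instead gives
\[
\big|Y-Y_s-\mu\rho(\psi-\psi_s)\big|\le C(2^{-\kappa s}+t)\psi.
\]
For fixed $s$, dominated convergence and lattice symmetry show that $Y_s/|k|^2$ and $\psi_s/|k|^2$ converge as $k\to0$ and $\rho\to1$. The ratio $|k|^2/\psi$ converges too. Since $s$ is arbitrary, $Y/\psi$ has a limit. If $\alpha\le2$, then $|k|^2/\psi\to0$, and the limit is $\mu$.\qed

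\section{Proof of Proposition~\ref{p:lace}}\label{s:lace}
We use Section~\ref{s:first} with $q=pD$, and call a step $y$ \emph{long} if $|y|>2^s$. The alternation between inclusion--exclusion and the Markov property follows Sakai \cite{S1}. The pivotal bonds used there are replaced by the long steps of the first occupied path.

\subsection{Derivation of the expansion}
Fix a path $\gamma$ of length $n$ and a configuration. Let $t_0=\sigma_0=0$. As long as these times exist in $[0,n]$, define recursively
\begin{align*}
t_{j+1}&=\min\{t>\sigma_j:\text{the step from time $t-1$ to $t$ is long}\},\\
\sigma_{j+1}&=\min\{t:i\rs t\text{ for some }i\in[t_j,t_{j+1})\}.
\end{align*}
We stop if $K[t_j,t_{j+1}-1]=0$. Otherwise $\sigma_{j+1}\ge t_{j+1}$. Whenever $t_{j+1}$ exists,
\begin{align}\label{ie}
K[t_j,n]=K[t_j,t_{j+1}-1]\,K[t_{j+1},n]\,\big(1-\ind{\sigma_{j+1}\text{ exists}}\big).
\end{align}

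Let $J_N$ be the indicator that $t_1,\sigma_1,\dots,t_N,\sigma_N$ exist and that $K[t_j,t_{j+1}-1]=1$ for all $j<N$. Let $I_N[0,n]=J_NK[t_N,n]\ind{t_{N+1}\text{ does not exist}}$. All these times are stopping times. Hence \eqref{ie} gives
\[
J_NK[t_N,n]=I_N[0,n]+\sum_{t=1}^nI_N[0,t-1]\,\ind{y_{t-1}\text{ is long}}\,K[t,n]-J_{N+1}K[t_{N+1},n],
\]
where $I_N[0,t-1]$ refers to the path stopped at time $t-1$. Start from $J_0K[t_0,n]=K[0,n]$ and iterate. The iteration ends because $J_N=0$ for $N>n$. Define
\[
\pi^{(N)}(x,n)=m_p^n\sum_{\gamma:\gamma_n=x}q(\gamma)\,\mE I_N[0,n].
\]
The variables $I_N[0,t-1]$ and $K[t,n]$ are independent, so \eqref{rep} yields \eqref{lace}.

At most one $I_N[0,n]$ is nonzero, which gives (a). The function $\pi^{(0)}$ is the sum of $m_p^nq(\gamma)W(\gamma)$ over paths with no long step. Putting the $\prec$-smallest step in front of a path does not change $W$. This gives (c).

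\subsection{Bounds on the expansion coefficients}
Suppose that $I_N[0,n]=1$, and set $t_{N+1}=n+1$. For $1\le j\le N$, there are $i_j\in[t_{j-1},t_j)$ and an occupied path $\Gamma_j$ that realizes $i_j\rs\sigma_j$.

These paths are bond-disjoint. If $j'\ge j+2$, then $i_{j'}\ge t_{j+1}>\sigma_j$, so $\Gamma_j$ and $\Gamma_{j'}$ are separated in time. If $\Gamma_j$ and $\Gamma_{j+1}$ shared a bond, then following $\Gamma_{j+1}$ through that bond and continuing along $\Gamma_j$ would give $i_{j+1}\rs\sigma_j$. This would force $\sigma_{j+1}\le\sigma_j<t_{j+1}$, a contradiction.

Remove from $\gamma$ the $N$ long steps that end at $t_1,\dots,t_N$, and cut it at $\sigma_1,\dots,\sigma_N$. This leaves unrestricted pieces on $[t_j,\sigma_j]$ and pieces without long steps on $[\sigma_j,t_{j+1}-1]$. On each piece $K=1$, and these events are decreasing and independent. By the Harris and BK inequalities, the contribution to $\mE I_N[0,n]$ from given times $t_j,\sigma_j,i_j$ is at most
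\[
\prod_{\text{pieces}}W(\text{piece})\ \prod_{j=1}^N\varphi(\gamma_{\sigma_j}-\gamma_{i_j},\sigma_j-i_j).
\]

The interval $[i_j,\sigma_j]$ contains the $j$th removed step and no other. With the steps of all the pieces fixed, the sums over the removed steps therefore factorize. Including its weight $m_p$, the $j$th sum is at most $h(\sigma_j-i_j)$, where, with $\nu=d/\alpha>2$,
\[
h(t)=\mu\sup_x\sum_yD^>(y)\varphi(x+y,t)\le CR^{-1}(R+t)^{-\nu}.
\]
Here we used the better of the two bounds $\|D^>\|_\infty F(t)$ and $\hat D^>(0)\sup_xf(x,t)$, together with Proposition~\ref{p:flow}(i).

Now sum over the pieces by \eqref{rep}. An unrestricted piece of length $b$ contributes $F(b)\le C$. A piece of length $b'$ without long steps contributes at most $F_s(b')$, because deleting the long bonds can only increase $W$. Writing $l_j=t_{j+1}-t_j$, we arrive at
\[
\sum_x\pi^{(N)}(x,n)\le\sum_{l_0+\dots+l_N=n+1}F_s(l_0-1)\prod_{j=1}^NT(l_{j-1},l_j),
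\]
where
\[
T(l,l')=\sum_{a=1}^l\ \sum_{b+b'+1=l'}h(a+b)F(b)F_s(b').
\]

Let $w(l)=1+l/R$. By Proposition~\ref{p:flow}(i), $\sum_{b'}w(b'+1)^{1+\epsilon}F_s(b')\le CR$. Since $\epsilon<\nu-2$,
\begin{align}
\sum_{l'}T(l,l')&\le C\sum_{a,b\ge0}(R+a+b)^{-\nu}\le CR^{2-\nu},\label{T1}\\
\sum_{l'}T(l,l')w(l')^{1+\epsilon}&\le Cl\sum_{b\ge0}(R+b)^{-\nu}w(b)^{1+\epsilon}\le CR^{2-\nu}w(l)^{1+\epsilon}.\label{T2}
\end{align}
Finally, $w(n)^{1+\epsilon}\le(N+1)\sum_{j=0}^Nw(l_j)^{1+\epsilon}$. In the $j$th term, sum over $l_N,\dots,l_{j+1}$ by \eqref{T1}, then over $l_j,\dots,l_1$ by \eqref{T2}, and then over $l_0$. Each term is at most $CR(CR^{2-\nu})^N$. As $R^{2-\nu}=2^{-\kappa s}$, this proves (b).\qed

\section{Proof of Proposition~\ref{p:exp}}\label{s:exp}
\emph{Susceptibility.} Thinning gives $\chi_p\ge\sum_n(p/\pc)^n$. For the upper bound, suppose that $p\le\pc$ and $Z_p(n)\ge\frac12$. For $\bw$ at time $n$ and $t<n$, let $\mathcal N$ be the number of occupied bonds from $\cC_t$ to $\cB^{\bw}_{t+1}$, and let $\Lambda$ be its conditional mean given these two sets. Then
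\[
\sum_{\bw}\mE_p\Lambda=pZ_p(t)Z_p(n-t-1)\le\pc A^2,\qquad\sum_{\bw}\mP_p(\mathcal N\ge1)=Z_p(n)\ge\tfrac12.
\]
With $M=4\pc A^2$, Markov's inequality gives $\sum_{\bw}\mE_p[\Lambda;\Lambda\le M]\ge\frac14$. Since $\pc\|D\|_\infty<1$, the conditional probability that $\mathcal N=1$ is at least $\Lambda e^{-C\Lambda}$. Hence $\sum_{\bw}\mP_p(\mathcal N=1)\ge c$.

When $\mathcal N=1$, the bond in question is occupied and pivotal. By Russo's formula, the lower derivative of $Z_p(n)$ in $p$ is thus at least $cn$ wherever $Z_p(n)\ge\frac12$. As $Z_{\pc}(n)\le A$, there is an $M'$ such that $Z_p(n)<\frac12$ at $p=\pc-M'/n$, for all large $n$. Submultiplicativity then gives $\chi_p\le2An$. So $\chi_p\le C/(\pc-p)$.

\emph{Upper bounds on the tails.} We use the relative-entropy method of \cite{DM,H2}. Let $p<\pc\le p'$, both near $\pc$. Explore $\cC$ by revealing the outgoing bonds of one vertex at a time, and stop after $|\cC|\wedge v$ vertices. Each vertex contributes relative entropy at most $C(p'-p)^2$. By the chain rule, the law of the exploration under $\mP_p$ has entropy at most $C(p'-p)^2\chi_p$ relative to its law under $\mP_{p'}$. Relative entropy dominates the squared Hellinger distance, so
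\[
\mP_{p'}(|\cC|\ge v)\le\frac{2\chi_p}v+C(p'-p)^2\chi_p.
\]
Taking $p=2\pc-p'$ and $v\to\infty$ gives $\Theta_{p'}\le C(p'-\pc)$. Taking $p'=\pc$ and $p=\pc-v^{-1/2}$ gives $\mP_{\pc}(|\cC|\ge v)\le Cv^{-1/2}$.

For $\theta$ we use the recursion of Kozma and Nachmias \cite{KN}; see also \cite{HH}. If $\cC_{3n}\ne\varnothing$ and $|\cC|<\xi n^2$, then $0<|\cC_t|\le\xi n$ for some $t\in[n,2n]$. The Markov property at the first such time gives
\[
\theta(3n)\le\frac C{n\sqrt\xi}+\xi n\,\theta(n)^2.
\]
If $n\theta(n)\le M$, the choice $\xi=M^{-4/3}$ gives $3n\theta(3n)\le(3C+3)M^{2/3}$, which is at most $M$ when $M$ is large. By induction and monotonicity, $\theta(n)\le C/n$.

\emph{Lower bounds on the tails.} Let $p=\pc$ and $V=\sum_{t\le n}|\cC_t|$. By \eqref{sp1}, $\mE|\cC_n|^2\le Cn$ and $\mE V^2\le Cn^3$. The first bound and the Cauchy--Schwarz inequality give $\theta(n)\ge c/n$. Next, $\mE V\ge n$, while $\mE[V;V<\xi n^2]\le C\sqrt\xi\,n$ by the upper bound just proved. For small $\xi$, the Cauchy--Schwarz inequality gives $\mP(V\ge\xi n^2)\ge c/n$.\qed

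\section{Proof of Theorem~\ref{thm:point}}\label{s:point}
\emph{Upper bound.} Fix $s\ge s_0$, and let $\lambda=c_02^{-s}$ with $c_0$ small. For $s'\in[s_0,s]$, put
\[
U_{s'}(\rho)=\sum_{x,n}f_{s'}(x,n)\cosh(\lambda x_1)\rho^n,\qquad B_{s'}=\frac1{X_{s'}(\rho)}-\frac1{U_{s'}(\rho)}\ge0,
\]
where $\rho<1$ is such that $U_s(\rho)<\infty$. By symmetry, $\cosh(\lambda x_1)$ may be replaced by $e^{\lambda x_1}$. Since $\cosh\ge1$, \eqref{flow} gives
\begin{align*}
\dot B_{s'}&\le\mu\sum_x\dot D_{s'}(x)(\cosh(\lambda x_1)-1)+\hat E_{s'}(0,\rho)\big(X_{s'}^{-2}-U_{s'}^{-2}\big)\\
&\le C\lambda^22^{(2-\alpha)s'}+2g_{s'}B_{s'}.
\end{align*}
Also $B_{s_0}\le C\lambda^2$, by finite range and exponential decay in time. As $\alpha<2$, we get $B_s\le Cc_0^22^{-\alpha s}$. For small $c_0$, \eqref{X} and \eqref{Xrho} now give $U_s(\rho)\le2X_s(\rho)\le C/(1-\rho)$.

The sequence $\sum_xf_s(x,n)e^{\lambda x_1}$ is submultiplicative, so its generating function $U_s$ diverges at its radius of convergence. That radius is therefore at least $1$, and Lemma~\ref{l:sub} shows that the sequence is bounded, uniformly in $s$. By \eqref{flow} and symmetry,
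\[
\dot f_s(x,n)\le Cn2^{-(d+\alpha)s}\exp(-c_02^{-s}\|x\|_\infty),\qquad f_{s_0}(x,n)\le Ce^{-c|x|}.
\]
Integration over $s$ gives $f(x,n)\le Cn|x|^{-d-\alpha}$ for $x\ne o$. Together with Proposition~\ref{p:flow}(i), this is the upper bound.

\emph{Lower bound.} Let $r=2^s\ge Mn^{1/\alpha}$, with $s$ an integer and $M$ a large constant. For $t\le n$, integrating \eqref{flow} gives $F(t)-F_s(t)\le Cnr^{-\alpha}$. The upper bound gives $\sum_{|y|>r/2}f(y,t)\le Cnr^{-\alpha}$. Since $F(t)\ge1$,
\begin{align}\label{mass}
\sum_{|y|\le r/2}f_s(y,t)\ge\tfrac12\qquad(t\le n).
\end{align}
Let $\tilde D(y)=D(y)\ind{r<|y|\le8r}$. For $i=0,1,2$, define $f^{(i)}\le f$ like $f_s$, but with $D_s+\frac i2\tilde D$ in place of $D_s$. We have $\|\tilde D\|_\infty\le Cr^{-d-\alpha}\le Cn^{-3}$ and $S(n-1)\le Cn$. Integrating Lemma~\ref{l:russo} therefore gives
\[
f^{(i+1)}\ge\tfrac\mu2f^{(i)}*\tilde D*f^{(i)}-Cf^{(i+1)}
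\]
at all times up to $n$. At these times it follows that
\begin{align}\label{jumps}
f\ge c\,f_s*\tilde D*f_s,\qquad f\ge c\,f_s*\tilde D*f_s*\tilde D*f_s.
\end{align}

If $|x|\ge4Mn^{1/\alpha}$, choose $r$ with $2r<|x|\le4r$. Then \eqref{mass} and the first bound in \eqref{jumps} give $f(x,n)\ge cnr^{-d-\alpha}$. Otherwise choose $r\in[4Mn^{1/\alpha},8Mn^{1/\alpha})$. For $|z|\le5r/2$ we have $\sum_y\tilde D(y)\tilde D(z-y)\ge cr^{-d-2\alpha}$. So \eqref{mass} and the second bound give $f(x,n)\ge c\binom n2r^{-d-2\alpha}\ge cn^{-d/\alpha}$.\qed

\section{Proof of Theorem~\ref{thm:conv}}\label{s:conv}
Throughout this section $p=\pc$, $\alpha<2$ and $d\le2\alpha$. Let $\beta=(d+\alpha)/3\le\alpha$, and put
\[
\varepsilon(M)=\sup_{n\ge1}\sum_{|x|>Mn^{1/\beta}}\varphi(x,n).
\]

\begin{proposition}\label{p:conv}
It is impossible that both $A=\sup_nZ(n)<\infty$ and $\lim_{M\to\infty}\varepsilon(M)=0$.
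\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:conv} assuming Proposition~\ref{p:conv}]
The upper bound in \eqref{point} implies both conditions, since $n^{1/\alpha}\le n^{1/\beta}$.

Statement (i) of Theorem~\ref{thm:limit} gives $A<\infty$. Statement (ii), applied along subsequences, gives $\liminf_nZ(kn^{-1/\alpha};n)/Z(n)\ge e^{-C|k|^\alpha}$ for every $k$. By the usual truncation inequality for characteristic functions, this implies tightness on the scale $n^{1/\alpha}$, and hence $\varepsilon(M)\to0$.

Finally, let $d=1$ and assume \eqref{IR}. Lemma~\ref{l:sub} gives $A<\infty$. The function $1\wedge(|x|/r)$ is subadditive, so summing over the steps of an occupied path gives
\[
\sum_{|x|>r}\varphi(x,n)\le nA^2\pc\sum_yD(y)\Big(1\wedge\frac{|y|}r\Big)\le Cnr^{-\beta}.
\]
Here we used $\beta\le\alpha$ and $\beta<1$. Thus $\varepsilon(M)\le CM^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:conv}]
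Assume both conditions. Then $\theta(n)\le C/n$ by Proposition~\ref{p:exp}. We show that, on every scale, a long connection has a bypass with probability bounded below.

Let $\mM$ be the measure on pairs $(\bw,\omega)$ obtained by summing $\mP(\,\cdot\,;\bo\to\bw)$ over $\bw$ at time $2n$. Let $\cB=\cC_n\cap\cB^{\bw}_n$. Then
\begin{align}\label{width}
\int|\cB|\,d\mM=Z(n)^2\le A^2.
\end{align}
For $\bv,\bv'\in\cB$, let $\tau(\bv,\bv')$ be the least $i$ such that some $\bz$ at time $n+i$ satisfies $\bv\to\bz$, $\bv'\to\bz$ and $\bz\to\bw$. We claim that there are $\xi,c_1>0$ such that, for all large integers $R$ and all $n\ge2R$, with $h=\lfloor\xi R\rfloor$,
\begin{align}\label{claim}
\mM\big(\tau(\bv,\bv')\in(h,R]\text{ for some }\bv,\bv'\in\cB\big)\ge c_1.
\end{align}
Given the claim, take $J$ values of $R$ for which the intervals $(h,R]$ are disjoint, and take $n$ large. The number of the corresponding events that occur is at most $J\wedge|\cB|^2\le\sqrt J\,|\cB|$. By \eqref{width}, $c_1J\le A^2\sqrt J$, which is false for large $J$.

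To prove \eqref{claim}, we choose $M$ large, then $\delta$ small, and then $\xi$ small. Put $r=M(3R)^{1/\beta}$ and
\[
q'(y)=c_0r^{-d-\alpha}\ind{\ell<|y|\le3r},
\]
with $c_0$ so small that $q'\le\pc D$. Note that $\sum_yq'(y)\le Cr^{-\alpha}\le C/R$. Let $I=\{n-h,\dots,n-1\}$. Let $\omega^-$ be the configuration in which the probabilities of the bonds starting at times in $I$ are reduced by $q'$. We recover $\omega$ from $\omega^-$ by independently occupying its vacant bonds at these times, each with probability at least $q'$. The measure $\mM^-$, defined like $\mM$ but from $\omega^-$, has total mass at least $1-hA^2\sum_yq'(y)\ge1-C\xi$.

Work now in $\omega^-$. Let $\bu,\bv,\bu'$ be the vertices at times $n-2R$, $n$, $n+R$ on the first occupied path to $\bw$. Distances below are spatial. For $t\in I$, define three sets:
\begin{itemize}
\item $\mathcal F_t$: the vertices at time $t$ that are reached from $\bu$ and lie within distance $r$ of $\bu$;
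\item $\mathcal G_t$: the vertices of $\cB^{\bu'}_{t+1}$ within distance $r$ of $\bu'$;
\item $\mathcal H_t$: the union of $\cB^{\bz}_{t+1}$ over all $\bz$ at time $n+h$ with $\bo\to\bz\to\bw$.
\end{itemize}
Call $t$ \emph{good} if $\bu$ and $\bu'$ are within distance $r$, $|\mathcal F_t|\ge\delta R$, $|\mathcal G_t|\ge\delta R$ and $|\mathcal H_t|\le\delta R/2$.

By the Markov property, the first condition fails on a set of $\mM^-$-measure at most $A^2\varepsilon(M)$. For the second, sum over $\bu$ and over the vertex of the path at time $t$. The portions before $\bu$ and after time $t$ each give a factor of at most $A$. The middle portion has duration in $[R,2R]$. It gives the expected number of vertices at time $t$ reached from a fixed $\bu$, on the event $|\mathcal F_t|<\delta R$. This is at most $\delta R\theta(R)+\varepsilon(M)$. So the second condition fails on measure at most $A^2(C\delta+\varepsilon(M))$, and so does the third, by time reversal. Finally, \eqref{sp2} gives $\int|\mathcal H_t|\,d\mM^-\le2hA^3$, so the fourth condition fails on measure at most $4A^3\xi/\delta$.

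We choose the constants so that these four bounds add up to at most $\frac18$ and $\mM^-$ has mass at least $\frac34$. By Markov's inequality, at least $h/2$ times are good on a set of $\mM^-$-measure at least $\frac12$.

If $t$ is good and $R$ is large, at least $\delta^2R^2/4$ bonds from $\mathcal F_t$ to $\mathcal G_t\setminus\mathcal H_t$ have length in $(\ell,3r]$. Suppose that $h/2$ times are good. Given $\omega^-$, at least one of these bonds is then occupied in $\omega$ with probability at least
\[
1-\exp\big(-c_0h\delta^2R^2r^{-d-\alpha}/8\big).
\]
This is bounded below uniformly in large $R$, because $r^{d+\alpha}=M^{d+\alpha}(3R)^3$.

Let $(\bx,\by)$ be such a bond, starting at time $t$. Let $\bv'$ be the vertex at time $n$ on an $\omega^-$-occupied path from $\by$ to $\bu'$. In $\omega$ we have $\bv,\bv'\in\cB$ and $\tau(\bv,\bv')\le R$. If $\tau(\bv,\bv')\le h$, some $\bz$ at time $n+h$ would satisfy $\bv\to\bz\to\bw$ and $\bv'\to\bz$. Since $\omega=\omega^-$ after time $n$, this would put $\by$ in $\mathcal H_t$. Hence $\tau(\bv,\bv')\in(h,R]$, and \eqref{claim} follows.
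\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and D.J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} \textbf{108} (1987).
\bibitem{AN} M. Aizenman and C.M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} \textbf{36} (1984).
\bibitem{CS1} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for long-range oriented percolation. I. \emph{Probab. Theory Related Fields} \textbf{142} (2008); arXiv:math/0703455.
\bibitem{CS2} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for long-range oriented percolation. II: Spatial correlation. \emph{Probab. Theory Related Fields} \textbf{145} (2009).
\bibitem{CS3} L.-C. Chen and A. Sakai. Critical two-point functions for long-range statistical-mechanical models in high dimensions. \emph{Ann. Probab.} \textbf{43} (2015).
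\bibitem{DM} V. Dewan and S. Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} \textbf{185} (2023).
\bibitem{G} G. Grimmett. \emph{Percolation}, 2nd edition. Springer (1999).
\bibitem{HH} R. van der Hofstad and M. Holmes. The survival probability and $r$-point functions in high dimensions. \emph{Ann. of Math.} \textbf{178} (2013).
\bibitem{HS} R. van der Hofstad and G. Slade. A generalised inductive approach to the lace expansion. \emph{Probab. Theory Related Fields} \textbf{122} (2002).
\bibitem{H1} T. Hutchcroft. Critical long-range percolation I: High effective dimension. arXiv:2508.18807.
\bibitem{H2} T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} \textbf{189} (2022).
\bibitem{H3} T. Hutchcroft. Pointwise two-point function estimates and a non-perturbative proof of mean-field critical behaviour for long-range percolation. arXiv:2404.07276.
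\bibitem{KN} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} \textbf{178} (2009).
\bibitem{NY1} B.G. Nguyen and W.-S. Yang. Triangle condition for oriented percolation in high dimensions. \emph{Ann. Probab.} \textbf{21} (1993).
\bibitem{NY2} B.G. Nguyen and W.-S. Yang. Gaussian limit for critical oriented percolation in high dimensions. \emph{J. Stat. Phys.} \textbf{78} (1995).
\bibitem{S1} A. Sakai. Mean-field critical behavior for the contact process. \emph{J. Stat. Phys.} \textbf{104} (2001).
\bibitem{S2} A. Sakai. Hyperscaling inequalities for the contact process and oriented percolation. \emph{J. Stat. Phys.} \textbf{106} (2002).
\end{thebibliography}

\end{document}
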